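\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\df}{\operatorname{def}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent{\bf Proof: }}

\title{On the stability of the reverse Brascamp-Lieb inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a stability estimate, with the optimal exponent, for Barthe's reverse Brascamp-Lieb inequality. It applies whenever the best constant is positive, attained or not. Functions with deficit $\delta$ are within $C\sqrt\delta$ in $L_1$ of products of Gaussian and log-concave factors. We also show that the inequality has a minimizer only if it has a Gaussian one.
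\end{abstract}

\noindent{\bf Introduction}

Let $B_i:\R^n\to\R^{n_i}$, $i\le m$, be surjective linear maps and let $c_i>0$ satisfy $\sum c_in_i=n$. To non-negative functions $f_i$ on $\R^{n_i}$ one associates
\[
\Sc f(y)=\sup\Big\{\prod_{i=1}^m f_i(x_i)^{c_i}\,;\ \sum_{i=1}^m c_iB_i^*x_i=y\Big\}.
\]
Barthe proved in \cite{Ba} that
\[
\int_{\R^n}\Sc f\ \ge\ \sqrt D\,\prod_{i=1}^m\Big(\int f_i\Big)^{c_i},
\qquad
D=\inf_{A_i>0}\frac{\det\big(\sum c_iB_i^*A_iB_i\big)}{\prod(\det A_i)^{c_i}},
\tag{RBL}
\]
and that Gaussian functions show $\sqrt D$ to be the best constant. This is the reverse form of the inequality of Brascamp and Lieb \cite{BL,Li}. Our aim is to describe the functions for which it is almost an equality.

Exact equality was studied in \cite{Ba} for functions of one variable. B\"or\"oczky, Kalantzopoulos and Xi \cite{BKX} found all the minimizers when the infimum $D$ is attained, and left open whether a minimizer can exist when it is not.

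For the direct inequality, stability has recently been understood to a large extent. After work of Bennett and Christ \cite{BC}, Ammari \cite{Am} obtained a sharp estimate when maximizers exist. Ammari and Figalli \cite{AF} determined when all near-maximizers are nearly Gaussian and proved a sharp estimate in that case. The reverse inequality is mentioned in \cite{Am} as a further goal. Here the only sharp result for general functions that we know of concerns the special case $B_i=I_n$, that is the Pr\'ekopa-Leindler inequality. It is due to Figalli, van Hintum and Tiba \cite{FHT}, and we will rely on it. Estimates for particular functions of one variable appear in \cite{BFH}.

We prove a sharp stability theorem for (RBL) as soon as $D>0$. It includes the case where no minimizer exists and near-minimizers are far from Gaussian, whose analogue for the direct inequality is covered neither by \cite{Am} nor by \cite{AF}.

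\medskip
In section 1 we state the theorem and go back to Barthe's transport argument. By iterating it, we show that every near-minimizer has the same scale as some Gaussian near-minimizer. This answers the question of \cite{BKX}.

\medskip
Section 2 contains the rest of the proof. The main point is that $\Sc f$ is almost a product in $m$ different ways, the $i$-th product having $f_i$ as a factor. A quantitative form of Bernstein's characterization of Gaussian laws then identifies $\Sc f$.

\medskip
In section 3 we show that neither the exponent nor the class of approximating functions can be improved. We also give an application to sums of sets lying in subspaces.

\section{A stable form of the reverse inequality}

We call $B=(B_i,c_i)_{i\le m}$ a {\it datum}, and we always assume $D>0$. A {\it density} is a Borel probability density. For a tuple $f$ of densities, $\Sc f$ is Lebesgue measurable, and the {\it deficit} of $f$ is
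\[
\df(f)=\log\Big(D^{-1/2}\int\Sc f\Big)\ge0 .
\]
Passing to Borel minorants, one sees that our results also hold for Lebesgue measurable $f_i$, with the inner or the outer integral. We write $\bar F=F/\int F$, $\Lambda_\#f$ for the image of $f$ by a map $\Lambda$, and $\gamma_A$ for the centered Gaussian density of covariance $A$. For a tuple $A=(A_i)$ of symmetric matrices let $[A]=\sum c_iB_i^*A_iB_i$. When all $A_i>0$, let
\[
\Phi(A)=\log\det[A]-\sum c_i\log\det A_i-\log D\ \ge 0 .
\]
Then $\inf\Phi=0$ and $\df((\gamma_{A_i})_i)=\Phi(A)/2$.

Two data are {\it equivalent} if $B_i'^*=\Lambda B_i^*\Lambda_i^{-1}$ for some linear isomorphisms $\Lambda,\Lambda_i$. The deficit of $(\Lambda_{i\#}f_i)$ for $B'$ then equals that of $f$ for $B$. Translating the $f_i$ does not change the deficit either.

A datum is {\it geometric} if $B_iB_i^*=I$ for all $i$ and $\sum c_iB_i^*B_i=I$. In this case $D=1$. We then identify $\R^{n_i}$ with $E_i=\im B_i^*$, and $B_i$ with the orthogonal projection $P_i$ onto $E_i$. Put $P_i^\perp=I-P_i$. For $\sigma\subset\{1,\dots,m\}$ let
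\[
H_\sigma=\bigcap_{i\in\sigma}E_i\cap\bigcap_{i\notin\sigma}E_i^\perp .
\]
We only keep the sets $\sigma$ with $H_\sigma\neq\{0\}$; they satisfy $\sum_{i\in\sigma}c_i=1$. These spaces are pairwise orthogonal, and $H_0$ denotes the orthogonal complement of their sum. A density on $\R^n$ is {\it standard} if it has the form
\[
g=g_0\otimes\bigotimes_\sigma h_\sigma ,
\]
where $h_\sigma$ is a log-concave density on $H_\sigma$ and $g_0$ is a Gaussian density on $H_0$ whose covariance commutes with all the $P_i$. The marginals $g_i$ of $g$ on the $E_i$ form a {\it standard tuple}. Such a tuple has deficit zero. By \cite{BKX}, when all $c_i<1$, every minimizing tuple of densities consists of translates of the members of a standard tuple.

We now attach a geometric datum to an arbitrary one. We use the following results of Bennett, Carbery, Christ and Tao \cite[Theorem 1.13, Proposition 3.6, Lemma 4.8]{BCCT}, rewritten for the adjoint maps.
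\begin{itemize}
\item One has $\sum c_i\dim(V\cap\im B_i^*)\le\dim V$ for every subspace $V$. When equality holds, $V$ is called {\it critical}.
\item $D$ is attained if and only if the datum is equivalent to a geometric one. This is the case if $\{0\}$ and $\R^n$ are the only critical subspaces.
\item Let $\{0\}=V_0\subset\dots\subset V_r=\R^n$ be critical subspaces. Split $\R^n$ orthogonally along this chain, and $\R^{n_i}$ along its preimage by $B_i^*$. Then the $B_i^*$ are block triangular, their $k$-th diagonal blocks define a datum with constant $D_k$, and $D=\prod D_k$.
\end{itemize}
Fix a maximal chain of critical subspaces and call the corresponding diagonal data the {\it factors} of $B$. A factor has no non-trivial critical subspace, so it is equivalent to a geometric datum. The orthogonal sum $B^0$ of these geometric data is the {\it model} of $B$. (Such degenerations are familiar from the invariant-theoretic approach to these inequalities, see \cite{GGOW}.) The model has a space $H_\sigma$ if and only if some factor has dimension one. Indeed, a non-zero component in a factor of a vector of $H_\sigma$ spans a critical line of that factor.

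\begin{theo}\label{main}
Let $B$ be a datum with $D>0$ and $c_i<1$ for all $i$. There is a constant $C$, depending only on $B$, with the following property. If $\delta>0$ and $f$ is a tuple of densities with $\df(f)\le\delta$, then there are a standard tuple $(g_i)$ of the model and affine isomorphisms $\Lambda_i:E_i\to\R^{n_i}$ such that $\tilde f_i=\Lambda_{i\#}g_i$ satisfy
\[
\sum_{i=1}^m\|f_i-\tilde f_i\|_1\le C\sqrt\delta .
\]
Moreover:
\begin{itemize}
\item[(a)] if $D$ is attained, $\tilde f$ can be chosen to be a minimizer of (RBL);
\item[(b)] if no factor has dimension one, the $\tilde f_i$ are Gaussian and can be chosen with $\df(\tilde f)\le C\delta$.
\end{itemize}
\end{theo}

\noindent{\bf Remark 1:} The condition $c_i<1$ only discards functions which play no role. Taking $V=\im B_1^*$ above shows that $c_1\le1$, and that if $c_1=1$ the maps $B_j$, $j\ge2$, remain surjective on $\ker B_1$. They form there a datum $B'$. Let $\kappa^2=\det B_1B_1^*$. Fubini's theorem gives $\int\Sc f\ge\kappa\int\Sc'(f_2,\dots,f_m)$, and letting $A_1=tI$, $t\to\infty$, gives $D\le\kappa^2D'$. Hence $\df'(f_2,\dots,f_m)\le\df(f)$, and the index $1$ can be removed. For geometric data the two deficits are equal whatever $f_1$ is. Thus the estimate by $C\sqrt\delta$ of the distance to the minimizers holds for all $(c_i)$ when $D$ is attained.

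\medskip
\noindent{\bf Remark 2:} The Hellinger distance used in \cite{Am,AF} would not be suitable here. In the Pr\'ekopa-Leindler inequality, the uniform densities on $[0,1]$ and $[0,1+s]$ have deficit of order $s^2$, while their Hellinger distance to the minimizers is of order $\sqrt s$. Our constant $C$ comes in part from a compactness argument and is not explicit. Outside cases (a) and (b), we do not claim that $\df(\tilde f)\le C\delta$.

\medskip
Two theorems will be used in section 2. The first is the sharp stability of the Pr\'ekopa-Leindler inequality \cite[Corollary 1.7]{FHT}. The assertion about $h$ is in a remark of the same paper.

\begin{theo}\label{PL}
Let $0<\la<1$, let $f,k$ be densities on $\R^d$, and let $h$ satisfy $h(\la x+(1-\la)u)\ge f(x)^\la k(u)^{1-\la}$ for all $x,u$. If $\int h\le1+\eta$, there is a log-concave density $\ell$ such that each of $f$, $k$, $\bar h$ is within $C(d,\la)\sqrt\eta$ in $L_1$ of a translate of $\ell$.
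\end{theo}

The second is a case of the forward-reverse Brascamp-Lieb theorem of Liu, Courtade, Cuff and Verd\'u \cite{LCCV}, see \cite[Theorem 1.3]{CL}.

\begin{theo}\label{FR}
Let $L_1,L_2$ be linear maps from $\prod_j\R^{n_j}$ to Euclidean spaces $W_1,W_2$. Let $c_j,d_1,d_2,\kappa>0$, with $\sum c_jn_j=d_1\dim W_1+d_2\dim W_2$. Suppose that for centered Gaussian functions, the condition
\[
\prod_j f_j(x_j)^{c_j}\le Q_1(L_1x)^{d_1}Q_2(L_2x)^{d_2}\quad\mbox{for all }x=(x_j)
\]
implies $\kappa\prod_j(\int f_j)^{c_j}\le(\int Q_1)^{d_1}(\int Q_2)^{d_2}$. Then the same implication holds for all non-negative measurable functions.
\end{theo}

Our first lemma is Barthe's transport argument \cite{Ba}, in which we keep the remainder terms. Let $f$ be a tuple of densities and $A$ a tuple of positive matrices. Let $\nabla\varphi_i$ be the Brenier map from $\gamma_{A_i^{-1}}$ to $f_i$ \cite{Br,Mc1}. The convex function $\varphi_i$ is finite on $\R^{n_i}$. By \cite{Mc2}, its Alexandrov Hessian satisfies
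\begin{equation}\label{MA}
\gamma_{A_i^{-1}}=f_i(\nabla\varphi_i)\det\nabla^2\varphi_i\quad\mbox{a.e.}
\end{equation}
Let $N$ be a random vector with density $\gamma_{[A]^{-1}}$, and set
\[
X_i=\nabla\varphi_i(B_iN),\qquad M_i=\nabla^2\varphi_i(B_iN),\qquad Y=\sum c_iB_i^*X_i .
\]

\begin{lem}\label{transport}
For every Borel function $\chi\ge0$,
\[
\E\,\frac{e^{\Phi(M)}\chi(Y)}{\prod f_i(X_i)^{c_i}}\le\frac{e^{\Phi(A)/2}}{\sqrt D}\int\chi .
\]
The law of $B_iN$ is within $\sqrt{\Phi(A)/c_i}$ in $L_1$ of $\gamma_{A_i^{-1}}$. Hence the law of $X_i$ is within the same distance of $f_i$.
\end{lem}

\pf The function $\Psi(x)=\sum c_i\varphi_i(B_ix)$ is convex, so
\[
\int\chi(\nabla\Psi)\det\nabla^2\Psi\le\int\chi
\]
(see \cite[section 4]{Mc2}). We have $\nabla\Psi(N)=Y$ and $\det\nabla^2\Psi(N)=De^{\Phi(M)}\prod(\det M_i)^{c_i}$. The first claim follows from (\ref{MA}) and the identity
\[
\prod\gamma_{A_i^{-1}}(B_ix)^{c_i}=D^{-1/2}e^{-\Phi(A)/2}\gamma_{[A]^{-1}}(x).
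\]

For the second, let $A_i'=(B_i[A]^{-1}B_i^*)^{-1}$ and $\Gamma_i=A_i^{1/2}A_i'^{-1}A_i^{1/2}$. Then $\sum c_i\tr\Gamma_i=n$ and $\tr([A]^{-1}[A'])=n$. The latter equality gives $\det[A']\le\det[A]$, so
\[
0\le\Phi(A')\le\Phi(A)+\sum c_i\log\det\Gamma_i .
\]
Therefore $\sum c_i\tr(\Gamma_i-I-\log\Gamma_i)\le\Phi(A)$. The $i$-th trace is twice the relative entropy of the law of $B_iN$ with respect to $\gamma_{A_i^{-1}}$, and Pinsker's inequality concludes. \qed

Thus, if $f$ and $A$ are both almost optimal, so is the random tuple $M$. The next lemma shows that $M$ lies about halfway between the scale of $A$ and the scale of $f$.

\begin{lem}\label{scale}
Let $\tau=1/(32m)$ and $K\ge1$. There are $\delta_0>0$ and $L$, depending only on $K$, $n$ and $(c_i)$, with the following property. Suppose that $\df(f)\le\delta$ with $0<\delta\le\delta_0$, and that for all $i$
\[
\int_{|x|>K}f_i\le\tau,\qquad\int_{f_i>K}f_i\le\tau .
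\]
Then there is a tuple $A$ with $\Phi(A)\le4\delta$ and $L^{-1}I\le A_i\le LI$.
\end{lem}

\pf Start from any $A$ with $\Phi(A)\le4\delta$. Fix $i$, and use coordinates in which $A_i$ is diagonal, with entries $a_k$. On a line parallel to the $k$-th axis, $\partial_k\varphi_i$ is non-decreasing. So the integral of $\partial_{kk}\varphi_i$ over the part of this line where $|\nabla\varphi_i|\le K$ is at most $2K$. Under $\gamma_{A_i^{-1}}$ the coordinates are independent and the $k$-th one has density at most $\sqrt{a_k/2\pi}$. Hence $M'=A_i^{-1/4}\,\nabla^2\varphi_i\,A_i^{-1/4}$ satisfies
\[
\int_{|\nabla\varphi_i|\le K}\tr M'\ \gamma_{A_i^{-1}}\le nK .
\]
On the other hand, by (\ref{MA}),
\[
\det M'(x)=(2\pi)^{-n_i/2}e^{-\langle A_ix,x\rangle/2}\big/f_i(\nabla\varphi_i(x)).
\]
Outside a set of $\gamma_{A_i^{-1}}$-measure at most $4\tau$, we have
\[
|\nabla\varphi_i|\le K,\quad f_i(\nabla\varphi_i)\le K,\quad \tr M'\le nK/\tau,\quad\langle A_ix,x\rangle\le n/\tau .
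\]
There $L_0^{-1}I\le M'\le L_0I$, with $L_0=L_0(K,n,m)$. Take $\delta_0$ such that $\sqrt{4\delta_0/c_i}\le4\tau$ for all $i$. By Lemma~\ref{transport}, with probability at least $3/4$,
\begin{equation}\label{half}
L_0^{-1}A_i^{1/2}\le M_i\le L_0A_i^{1/2}\quad\mbox{for all }i .
\end{equation}
Apply Lemma~\ref{transport} to a Borel majorant of $\Sc f$ with the same integral. By Jensen's inequality, $\E\Phi(M)\le\delta+\Phi(A)/2\le3\delta$. Since $\Phi\ge0$, some value of $M$ satisfies both (\ref{half}) and $\Phi(M)\le4\delta$.

We replace $A$ by this value and repeat. If the eigenvalues of the $A_i$ lie in $[1/\kappa,\kappa]$, the new ones lie in $[1/\kappa',\kappa']$ with $\kappa'=L_0\sqrt\kappa$. After finitely many steps $\kappa\le2L_0^2$. \qed

\begin{coro}\label{exist}
(RBL) has a minimizer if and only if $D$ is attained, that is, if and only if it has a Gaussian minimizer.
\end{coro}

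\pf A minimizer satisfies the hypothesis of Lemma~\ref{scale} for some $K$ and all small $\delta>0$. Letting $\delta\to0$, we get by compactness a tuple with $\Phi(A)=0$. The converse is clear. \qed

\section{Near-equality cases}

From now on $C$ and $c$ denote positive constants depending only on the datum, which may change from line to line.

\subsection{The Gaussian case}

The first lemma is essentially in \cite[section 2]{Am}; we give the short proof. The normalization $[I]=I$ is also used in \cite{AF}.

\begin{lem}\label{geom}
Let $B^0$ be any geometric datum. There are $\eta_0>0$ and $C$, depending only on $B^0$, with the following property. If a datum $B$ equivalent to $B^0$ satisfies $\Phi(I)\le\eta\le\eta_0$ and $\|[I]-I\|\le\eta$, then $B_i^*=\Lambda B_i^{0*}\Lambda_i^{-1}$, where $\Lambda$ and the $\Lambda_i$ are within $C\sqrt\eta$ of orthogonal maps.
\end{lem}

\pf Write $B_i^*=\Lambda B_i^{0*}\Lambda_i^{-1}$ and $A_i=(\Lambda_i^*\Lambda_i)^{-1}$. Until the last line of the proof, $\Phi$ and $[\,\cdot\,]$ refer to $B^0$. We have $\Phi(A)\le\eta$.

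The invertible $(a,a_i)$ with $aB_i^{0*}=B_i^{0*}a_i$ form a closed group, and $a=\sum c_iB_i^{0*}a_iB_i^0$. Replacing $(\Lambda,\Lambda_i)$ by $(\Lambda a^{-1},\Lambda_ia_i^{-1})$ replaces $A_i$ by $a_iA_ia_i^*$. We choose this element so as to minimize $\sum c_i\tr(X_i^2)$, where $X_i=\log A_i$. The minimum exists because this is a proper function of $(a_i)$.

Let $\mathcal N$ be the space of symmetric tuples $Z$ with $Z_iB_i^0=B_i^0[Z]$ for all $i$. For $Z\in\mathcal N$, the element $(e^{t[Z]},e^{tZ_i})$ belongs to the group. Differentiating at $t=0$ gives $\sum c_i\tr(X_iZ_i)=0$, so $X$ is orthogonal to $\mathcal N$.

By the Cauchy-Binet formula, $\det[e^{tX}]$ is a positive combination of exponentials of $t$. So $t\mapsto\Phi(e^{tX})$ is convex. It vanishes at $0$ with its derivative, and its second derivative there is
\[
\sum c_i\tr(X_i^2)-\tr([X]^2)=\sum c_i\|X_iB_i^0-B_i^0[X]\|_{HS}^2\ge c\|X\|^2 .
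\]
Taylor's formula near $0$ and convexity give $\Phi(e^X)\ge c\min(\|X\|^2,\|X\|)$. Hence $\|X\|\le C\sqrt\eta$, and the $\Lambda_i$ are almost orthogonal. So is $\Lambda$, because $\Lambda\Lambda^*=\sum c_iB_i^*\Lambda_i\Lambda_i^*B_i$. \qed

\begin{lem}\label{model}
Consider a datum equivalent to the given one, still denoted by $B$, with $[I]=I$ and $\Phi(I)\le\eta\le\eta_0$. After orthogonal changes of variables, $\|B_i-B_i^0\|\le C\sqrt\eta$, where $B^0$ is the model. In particular, if $D$ is attained, then $B$ is equivalent to its model.
\end{lem}

\pf Here $D=e^{-\Phi(I)}\ge e^{-\eta}$. Write $B_i^*$ in block triangular form along the chain, with diagonal blocks $C_{ik}$ and off-diagonal part $O_i$. Put $J_k=\sum_ic_iC_{ik}C_{ik}^*$. Since $[I]=I$, we have $J_k\le I$ and
\[
\sum_k\tr(I-J_k)=\sum_ic_i\|O_i\|_{HS}^2 .
\]
Moreover $D_k\le\det J_k\le1$, so
\[
e^{-\eta}\le\prod D_k\le\prod\det J_k\le\exp\Big(-\sum_k\tr(I-J_k)\Big).
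\]
Therefore $\|O_i\|\le C\sqrt\eta$, $\|J_k-I\|\le\eta$ and $\log\det J_k-\log D_k\le\eta$. It remains to apply Lemma~\ref{geom} to each factor. The last assertion is the case $\eta=0$. \qed

\subsection{The sections of the sup-convolution}

In this subsection all $c_i<1$. We call $f$ {\it admissible} if the $f_i$ are bounded, upper semicontinuous and compactly supported densities. Then $\Sc f$ has the same three properties.

Fix an index $i$ and put $\la=c_i$. Write the points of $\R^n$ as $B_i^*u+v$ with $u\in\R^{n_i}$ and $v\in\ker B_i$. Normalize $dv$ so that $du\,dv$ is Lebesgue measure. Let $f$ be admissible, and let $F\ge\Sc f$ be a bounded Borel function with compact support. We set
\[
F_v(u)=F(B_i^*u+v),\qquad G(v)=\int F_v ,
\]
\[
k_v(u)=\sup\Big\{\prod_{j\ne i}f_j(x_j)^{c_j/(1-\la)}\,;\ \sum_{j\neq i}c_jB_j^*x_j=(1-\la)B_i^*u+v\Big\},
\]
and $G_0(v)=(\int k_v)^{1-\la}$. By definition,
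\begin{equation}\label{fibre}
F_v(\la x+(1-\la)u)\ge f_i(x)^\la k_v(u)^{1-\la} .
\end{equation}
So $G\ge G_0$ by the Pr\'ekopa-Leindler inequality. Where $G>0$, let $d(v)=1-G_0(v)/G(v)\in[0,1]$. Finally let $V$ be a random vector with density $\bar G$.

\begin{lem}\label{sections}
If $\int F\le e^\delta\sqrt D$ with $\delta>0$, then $\E\,d(V)\le\delta$. There is a log-concave density $\ell_i$ with $\|f_i-\ell_i\|_1\le C\sqrt\delta$. For any such $\ell_i$ there is a Borel map $\phi$ such that
\[
e(v)=\|\bar F_v-\ell_i(\cdot-\phi(v))\|_1\qquad\mbox{satisfies}\qquad\E\,e(V)^2\le C\delta .
\]
The constants depend only on $n$ and $c_i$.
\end{lem}

\pf Define $(u,v)$ as a linear function of $(x_j)_{j\ne i}$ by the relation $\sum_{j\neq i}c_jB_j^*x_j=(1-\la)B_i^*u+v$. We claim that for all non-negative measurable functions, the condition
\[
\prod_{j\ne i}f_j(x_j)^{c_j}\le Q_1(u,v)^{1-\la}Q_2(v)^\la
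\]
implies
\begin{equation}\label{mixed}
\sqrt D\prod_{j\ne i}\Big(\int f_j\Big)^{c_j}\le\Big(\int Q_1\Big)^{1-\la}\Big(\int Q_2\Big)^\la .
\end{equation}
The dimensions match, so by Theorem~\ref{FR} we may assume that all the functions are centered Gaussians. Then $Q_1(u,v)=Q(v)g(u-Tv)$, with $g$ a Gaussian density and $T$ linear. Take $g$ as the $i$-th function. By the log-concavity of $g$, the sup-convolution of the resulting tuple at $B_i^*u+v$ is at most
\[
g(u-(1-\la)Tv)\,Q(v)^{1-\la}Q_2(v)^\la .
\]
Now (RBL) and H\"older's inequality give (\ref{mixed}).

Apply the claim to our $f_j$, with $Q_2=G_0+\eta e^{-|v|^2}$ and $Q_1(u,v)=k_v(u)Q_2(v)^{-\la/(1-\la)}$. Then $\int Q_1\le\int Q_2$. Letting $\eta\to0$, we get $\int G_0\ge\sqrt D$. Thus $\E\,d(V)\le1-e^{-\delta}\le\delta$.

If $d(v)\le1/2$, Theorem~\ref{PL} applies to $f_i$, $\bar k_v$ and $F_v/G_0(v)$, by (\ref{fibre}). So $f_i$ is within $C\sqrt{d(v)}$ of a log-concave density, and $\bar F_v$ is within $C\sqrt{d(v)}$ of a translate of $f_i$. Both facts are trivial if $d(v)>1/2$. Choosing $v$ with $d(v)\le\delta$ provides $\ell_i$. For $\phi(v)$, take the first point of a fixed dense sequence at which $e(v)$ is within $\sqrt\delta$ of its infimum over all translations. \qed

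Let $\mathcal L_K$ be the class of log-concave densities with barycenter of norm at most $K$ and covariance between $K^{-1}I$ and $KI$. It is stable under taking marginals. Its members satisfy
\begin{equation}\label{lc}
\ell(x)\le C_Ke^{-|x|/C_K},\qquad\|a_\#\ell-\ell\|_1\le C_K(\|T\|+|t|)
\end{equation}
for $a(x)=x+Tx+t$ with $\|T\|\le1/2$. The first bound is classical, see \cite{BGVV}. It shows that the convex set $\{\ell>s\}$ lies in a ball of radius $C_K\log(C_K/s)$. By the co-area formula $\int(1+|x|)\,|\nabla\ell|$ is then bounded, $|\nabla\ell|$ being a measure. This gives the second bound.

\medskip
\noindent{\bf Normalization.} Let $f$ be admissible with $\df(f)\le\delta$, where $\delta>0$ is small, and put $\eps=\sqrt\delta$. Take the $\ell_i$ from Lemma~\ref{sections}. Change variables so that they are centered with identity covariance.

By (\ref{lc}), the hypothesis of Lemma~\ref{scale} holds with $K=K(n,m)$. Here we use that $\int_{f_i>K}f_i\le2\|f_i-\ell_i\|_1$ when $K\ge2\sup\ell_i$. Let $A$ be the tuple given by that lemma. We pass to the equivalent datum $[A]^{-1/2}B_i^*A_i^{1/2}$ and apply Lemma~\ref{model}. We are then in the following situation:
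\[
[I]=I,\quad\Phi(I)\le4\delta,\quad\|B_i-B_i^0\|\le C\eps,\quad\|f_i-\ell_i\|_1\le C\eps,\quad\ell_i\in\mathcal L_C .
\tag{N}
\]
If $D$ is attained, Lemmas~\ref{geom} and~\ref{model} allow a further bounded change of variables, after which (N) holds with $B=B^0$.

We now show that the translation $\phi(v)$ hardly depends on $v$. The proof uses Gaussian weights with random centers. This is a variant of Ball's observation that extremizers are stable under convolution (see \cite{Ba}).

\begin{lem}\label{shear}
Assume (N), with $\delta$ small enough, and let $F=\Sc f$. For each $i$ there is $b_i$ with $|b_i|\le C$ such that
\[
\iint\big|\bar F(B_i^*u+v)-\ell_i(u-b_i)\bar G(v)\big|\,du\,dv\le C\eps .
\]
Moreover $\PP(|V|>r)\le Ce^{-r/C}+C\eps$ for all $r>0$.
\end{lem}

\pf {\it Step 1: tails.} Lemma~\ref{transport}, with $A=I$ and $\chi=F1_S$, gives $\PP(Y\in S)\le e^{3\delta}\int_S\bar F$ for every Borel set $S$. The law of $X_j$ is within $C\eps$ of $\ell_j$. Taking for $S$ a ball, we get
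\[
\int_{|y|>r}\bar F\le Ce^{-r/C}+C\eps .
\]
Let $\rho(v)=|v|+|\phi(v)|$. If $e(v)\le1/4$, then $\bar F_v$ gives mass at least $1/2$ to a ball $|u-\phi(v)|\le C$. On this ball $|B_i^*u+v|\ge c\rho(v)-C$. Hence
\begin{equation}\label{tail}
\PP(\rho(V)>r)\le C_1(e^{-r/C_1}+\eps).
\end{equation}

{\it Step 2: Gaussian weights.} Let $R\ge1$; the constants below do not depend on $R$. Denote by $\gamma$ the density $\gamma_{R^2I}$, in any dimension. Given points $z_j\in\R^{n_j}$, put $z=\sum c_jB_j^*z_j$ and
\[
f_j^z=\frac{f_j\,\gamma(\cdot-z_j)}{f_j*\gamma(z_j)},\qquad
F^z=\frac{F\,\gamma(\cdot-z)}{\prod\big(f_j*\gamma(z_j)\big)^{c_j}} .
\]
If $y=\sum c_jB_j^*x_j$, the relation $[I]=I$ gives $\sum c_j|x_j|^2-|y|^2=\sum c_j|x_j-B_jy|^2$. Applying this to the points $x_j-z_j$ and keeping only the term $j=i$, we obtain
\begin{equation}\label{gain}
F^z(y)\ge\exp\Big(\frac{\la\,|x_i-z_i-B_i(y-z)|^2}{2R^2}\Big)\prod_jf_j^z(x_j)^{c_j} .
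\end{equation}
Write $\int F^z=\sqrt D\,w(z_1,\dots,z_m)$. By (RBL), $w\ge1$.

Apply Lemma~\ref{transport} to the densities $f_j*\gamma$, with $A=I$ and $\chi=F*\gamma$. Since $D=e^{-\Phi(I)}$, it yields random vectors $Z_j$ with $\E\,w(Z_1,\dots,Z_m)\le e^{5\delta}$. The law of $Z_j$ is within $C\eps$ of $\ell_j*\gamma$. So with probability at least $1/2$, all $|Z_j|\le CR$. We can therefore fix points $z_j$ with
\[
|z_j|\le CR,\qquad w\le1+C\delta .
\]
Define $G^z$, $k^z_v$ and $d^z$ from $(f^z,F^z)$ as before. By Lemma~\ref{sections},
\begin{equation}\label{dz}
\int d^z\,\overline{G^z}\le C\delta .
\end{equation}

{\it Step 3: the weighted sections are almost equal.} Let $\beta(p,q)$ be the supremum of $|\int\chi\,(p-q)|$ over the $1$-Lipschitz functions with $|\chi|\le2$. Fix $v$ with $d^z(v)\le1/2$. Since $B_iv=0$, (\ref{gain}) gives for $u=\la x+(1-\la)u'$
\[
F^z_v(u)\ge e^{\Delta(x,u)}f_i^z(x)^\la k^z_v(u')^{1-\la},\qquad
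\Delta(x,u)=\frac{\la\,|x-z_i+B_iz-B_iB_i^*u|^2}{2R^2} .
\]
Apply Lemma~\ref{transport} to the Pr\'ekopa-Leindler datum with weights $\la,1-\la$, the densities $f_i^z$ and $\overline{k^z_v}$, $A=I$ and $\chi=F_v^z1_S$. We get a pair $(X,U)$, where $X$ has density $f_i^z$, such that for all Borel sets $S$
\[
\E\,e^{\Delta(X,U)}1_S(U)\le\frac1{1-d^z(v)}\int_S\overline{F_v^z} .
\]
Hence $\E\Delta(X,U)\le2d^z(v)$, and the law of $U$ is within $4d^z(v)$ of $\overline{F_v^z}$ in $L_1$. Let $\nu$ be the law of $(B_iB_i^*)^{-1}(X-z_i+B_iz)$, which does not depend on $v$. As $B_iB_i^*$ is close to $I$,
\begin{equation}\label{nu}
\beta(\overline{F_v^z},\nu)\le CR\sqrt{d^z(v)} .
\end{equation}
This is trivially true when $d^z(v)>1/2$.

Write $z=z'+z''$ with $z'\in\im B_i^*$ and $z''\in\ker B_i$. Let $\omega(u)=\exp(-|B_i^*u-z'|^2/2R^2)$. Then $\overline{F^z_v}$ is proportional to $\bar F_v\,\omega$. Let $q_t$ be the density proportional to $\ell_i(\cdot-t)\,\omega$. For $|t|\le R$ we have $\int\ell_i(\cdot-t)\,\omega\ge c_0>0$. So, if $\rho(v)\le R$ and $e(v)\le c_0/2$,
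\[
\|\overline{F^z_v}-q_{\phi(v)}\|_1\le Ce(v),\qquad
\overline{G^z}(v)\ge\bar G(v)\,e^{-|v-z''|^2/2R^2}\int\bar F_v\,\omega\ge c\,\bar G(v).
\]
The event $e(V)>c_0/2$ has probability at most $C\delta$. With (\ref{dz}) and (\ref{nu}) we obtain
\begin{equation}\label{second}
\E\big[\beta(q_{\phi(V)},\nu)^2\,1_{\rho(V)\le R}\big]\le CR^2\delta .
\end{equation}

{\it Step 4: $q_t$ determines $t$.} Let $|t|,|t'|\le R$ and $p_t=q_t(\cdot+t)$. This density is proportional to $\ell_i\,\omega(\cdot+t)$, so $p_t\le\ell_i/c_0$. Moreover $\nabla_t\log p_t(x)=-B_iB_i^*(x-m_t)/R^2$, where $m_t$ is the barycenter of $p_t$. Therefore
\[
\|p_t-p_{t'}\|_1\le\frac{C|t-t'|}{R^2}\le\frac CR\min(1,|t-t'|).
\]
The density $p_t$ gives mass at least $1/2$ to the ball of radius $C$. Testing with $\arctan\langle x-t,\theta\rangle$, where $\theta$ is the direction of $t'-t$, we find
\[
\beta\big(p_t(\cdot-t),p_t(\cdot-t')\big)\ge c\min(1,|t-t'|).
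\]
So there is a constant $R_0$ such that $\beta(q_t,q_{t'})\ge c\min(1,|t-t'|)$ whenever $R\ge R_0$.

{\it Step 5: summation over the scales.} Let $V'$ be an independent copy of $V$. Put
\[
\xi=\min(1,|\phi(V)-\phi(V')|),\qquad\rho^*=\max(\rho(V),\rho(V')).
\]
By (\ref{second}) and Step 4, $\E[\xi^21_{\rho^*\le R}]\le CR^2\delta$ for every $R\ge R_0$. Let $R_k=2^kR_0$, and let $k^*$ be the first index with $e^{-R_k/C_1}\le\eps$. The Cauchy-Schwarz inequality and (\ref{tail}) give
\begin{align*}
\E\xi&\le CR_0\eps+\sum_{k=1}^{k^*}CR_k\eps\,\PP(\rho^*>R_{k-1})^{1/2}+\PP(\rho^*>R_{k^*})\\
&\le C\eps\Big(1+\sum_{k\ge1}R_ke^{-R_{k-1}/2C_1}\Big)\le C\eps .
\end{align*}
Hence some value $b_i$ of $\phi(V')$ satisfies $\E\min(1,|\phi(V)-b_i|)\le C\eps$. By (\ref{tail}), $|b_i|\le C$. By (\ref{lc}),
\[
\E\|\bar F_V-\ell_i(\cdot-b_i)\|_1\le\E\,e(V)+C\,\E\min(1,|\phi(V)-b_i|)\le C\eps ,
\]
which is the statement. \qed

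\subsection{Densities which almost split}

The case $\eps=0$ of the next result is an extension of Bernstein's theorem found by Courtade \cite{Co}. Stability results for Bernstein's theorem in weaker metrics are in \cite{MK}. We need an error which is linear in $\eps$ in the $L_1$ norm. We denote by $\mu_E$ the marginal of $\mu$ on a subspace $E$.

\begin{prop}\label{bern}
Consider a geometric datum and $K\ge1$. There is a constant $C$ with the following property. Let $\mu$ be a density on $\R^n$. Suppose that for each $i$ there are $\ell_i\in\mathcal L_K$ on $E_i$ and a density $\nu_i$ on $E_i^\perp$ with $\|\mu-\ell_i\otimes\nu_i\|_1\le\eps$. Then $\|\mu-g\|_1\le C\eps$ for some standard density $g$.
\end{prop}

\pf The hypothesis passes to the marginal of $\mu$ on any subspace invariant under all the $P_i$. It implies
\begin{equation}\label{split}
\|\mu-\mu_{E_i}\otimes\mu_{E_i^\perp}\|_1\le3\eps .
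\end{equation}

{\it Step 1: the case $H_0=\R^n$.} No non-zero vector belongs to $E_i\cup E_i^\perp$ for all $i$. This has two consequences.

First, there is $\kappa>0$ such that every $y$ satisfies $\min(|P_iy|,|P_i^\perp y|)\ge\kappa|y|$ for some $i$.

Second, consider the $2^m$ products $M=Q_m\cdots Q_1$ with $Q_i\in\{P_i,P_i^\perp\}$. They have norm at most some $\theta<1$, and $\sum_M|M\xi|^2=|\xi|^2$. Suppose that $p$ is analytic near $0$ and
\begin{equation}\label{cauchy}
p(\xi)=p(P_i\xi)+p(P_i^\perp\xi)\quad\mbox{for all }i .
\end{equation}
Its homogeneous part $p_d$ of degree $d$ satisfies $p_d(\xi)=\sum_Mp_d(M\xi)$. For $d\ge3$, the maximum of $|p_d|$ on the sphere is thus at most $\theta^{d-2}$ times itself, so $p_d=0$. Hence $p$ is a polynomial of degree at most $2$ with $p(0)=0$. The matrix of its quadratic part commutes with the $P_i$.

Let $\mathcal G$ be the set of standard densities, which are now Gaussian. If the result fails, there are densities $\mu_k$ satisfying the hypothesis with $\eps_k$ and such that $\operatorname{dist}(\mu_k,\mathcal G)>k\eps_k$. Then $\eps_k\to0$. By (\ref{lc}) and $\sum c_iP_i=I$,
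\[
\int_{|y|>r}\mu_k\le Ce^{-r/C}+C\eps_k,\qquad\|\mu_k(\cdot+t)-\mu_k\|_1\le C|t|+C\eps_k .
\]
By the Kolmogorov-Riesz theorem, we may assume that $\mu_k\to\mu$ in $L_1$. The limit has exponential tails and splits exactly along each $E_i$. So $\log\hat\mu$ satisfies (\ref{cauchy}), and $\mu\in\mathcal G$.

Choose $g_k\in\mathcal G$ with $\eta_k=\|\mu_k-g_k\|_1\le2\operatorname{dist}(\mu_k,\mathcal G)$. Then $\eta_k\to0$ and $\eps_k/\eta_k\to0$. Affine maps whose linear part commutes with the $P_i$ preserve $\mathcal G$ and (\ref{split}). So we may assume that $g_k=\gamma$, the density $\gamma_I$. Write $\mu_k=\gamma+\eta_k\zeta_k$, and set
\[
\Pi_i\zeta=\zeta_{E_i}\otimes\gamma_{E_i^\perp},\qquad\Pi_i^\perp\zeta=\gamma_{E_i}\otimes\zeta_{E_i^\perp} .
\]
Then $\|\zeta_k\|_1=1$, and (\ref{split}) gives
\begin{equation}\label{lin}
\|\zeta_k-\Pi_i\zeta_k-\Pi_i^\perp\zeta_k\|_1\le3\eps_k/\eta_k+\eta_k\to0 .
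\end{equation}
On the set where $|P_iy|$ and $|P_i^\perp y|$ both exceed $\kappa r$, the integrals of $|\Pi_i\zeta_k|$ and $|\Pi_i^\perp\zeta_k|$ are at most $\int_{|y|>\kappa r}\gamma$. Therefore
\begin{equation}\label{tight}
\limsup_k\int_{|y|>r}|\zeta_k|\le2m\int_{|y|>\kappa r}\gamma .
\end{equation}
Using (\ref{lin}) for each $i$ in turn, we get
\[
\zeta_k=\sum_M(M_\#\zeta_k)*\gamma_{I-MM^*}+o(1)\quad\mbox{in }L_1 .
\]
The Gaussian densities in this sum are non-degenerate. So the Kolmogorov-Riesz theorem applies again, and a subsequence of $(\zeta_k)$ converges in $L_1$ to some $\zeta$.

By (\ref{tight}), $\hat\zeta$ is entire, and by (\ref{lin}), $\hat\zeta/\hat\gamma$ satisfies (\ref{cauchy}). Thus $\zeta$ is the derivative at $s=0$ of a curve $s\mapsto\gamma_{I+sT}(\cdot-sb)$ in $\mathcal G$. The point $s=\eta_k$ of this curve is at distance $o(\eta_k)$ from $\mu_k$. This contradicts the choice of $g_k$.

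{\it Step 2: the spaces $H_\sigma$.} By Step 1, $\mu_{H_0}$ is within $C\eps$ of a Gaussian density $g_0$ of the required form. As above, we may assume $g_0=\gamma_I$. We add the spaces $H_\sigma$ one at a time.

Let $H'$ be the sum of $H_0$ and of the spaces already treated. Assume that $\mu_{H'}$ is within $C\eps$ of a standard density $g'$ with Gaussian factor $g_0$. Let $k(w,\cdot)$ be the conditional density of the $H_\sigma$-component given the $H'$-component $w$. Then $\mu_{H'\oplus H_\sigma}$ is within $C\eps$ of $g'(w)k(w,y)$. For $i\in\sigma$, let $R_i$ be the conditional expectation given $P_iw$ under $g'$. Since $H_\sigma\subset E_i$ and $g'$ splits along $E_i$, (\ref{split}) gives
\begin{equation}\label{cond}
\int_{H_\sigma}\|k(\cdot,y)-R_ik(\cdot,y)\|_{L_1(g')}\,dy\le C\eps .
\end{equation}

We claim that for every $a\in L_1(g')$,
\begin{equation}\label{cheeger}
\Big\|a-\int ag'\Big\|_{L_1(g')}\le C\sum_{i\in\sigma}\|a-R_ia\|_{L_1(g')} .
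\end{equation}
Let $R$ be the product of the $R_i$, $i\in\sigma$. For $\sigma'\ne\sigma$ we have $\sigma\not\subset\sigma'$, as both sets have total weight $1$. So $R$ integrates out every $H_{\sigma'}$ contained in $H'$. On $H_0$ it acts as the Mehler operator of the product of the $P_i$, $i\in\sigma$.

A vector $x\in\bigcap_{i\in\sigma}E_i$ lies in $H_\sigma$, because $|x|^2=\sum c_j|P_jx|^2$. So this product of projections has norm $\theta'<1$ on $H_0$. By the expansion in Hermite polynomials, $R$ has norm at most $\theta'$ on the functions of mean zero in $L_2(g')$.

Let $W,W'$ be independent with density $g'$. Let $W^*$ be obtained from $W$ by resampling its $E_i^\perp$-component, successively for all $i\in\sigma$. If $a$ is an indicator function of mean $s$, then
\begin{align*}
\E|a(W)-a(W^*)|&=2\Big(s-\int a\,(Ra)\,g'\Big)\ge2(1-\theta')s(1-s)\\
&=(1-\theta')\,\E|a(W)-a(W')| .
\end{align*}
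Integrating over level sets extends the inequality between the two extreme terms to all $a$. By the triangle inequality, $\E|a(W)-a(W^*)|\le2\sum_{i\in\sigma}\|a-R_ia\|_{L_1(g')}$. This proves (\ref{cheeger}).

By (\ref{cond}) and (\ref{cheeger}), $\mu_{H'\oplus H_\sigma}$ is within $C\eps$ of $g'\otimes\mu_{H_\sigma}$. Finally, for $i\in\sigma$, $\mu_{H_\sigma}$ is within $\eps$ of the marginal $h_\sigma$ of $\ell_i$, which is log-concave. This completes the induction. \qed

\subsection{The general case}

\noindent{\bf Proof of Theorem~\ref{main}: } If $\delta$ exceeds a fixed $\delta_0>0$, take for $\tilde f$ a Gaussian tuple of deficit at most $\delta_0$, and of deficit zero if $D$ is attained. So let $\delta$ be small.

Each $f_i$ dominates a positive combination of indicator functions of compact sets whose integral is as close to $1$ as we wish. At the cost of doubling $\delta$, we may thus assume that $f$ is admissible, and then that (N) holds. Let $\mu=\overline{\Sc f}$. Let $\mu_i$ be the density $\ell_i(u-b_i)\bar G(v)$ of Lemma~\ref{shear} for the index $i$, so that $\|\mu-\mu_i\|_1\le C\eps$.

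We first show that
\begin{equation}\label{move}
\|(I+T)_\#\mu-\mu\|_1\le C\eps\qquad\mbox{if }\|T\|\le C\eps .
\end{equation}
Suppose that $T=B_j^*T'$ with $\|T'\|\le C\eps$. In the coordinates attached to the index $j$, the map $I+T$ is $(u,v)\mapsto(u+T'B_j^*u+T'v,v)$. By (\ref{lc}) and the tail estimate of Lemma~\ref{shear}, it moves $\mu_j$ by at most
\[
C\eps+C\,\E\min(1,\eps|V|)\le C\eps .
\]
This gives (\ref{move}) for such $T$. In general put $T_k=I+\sum_{j\le k}c_jB_j^*B_jT$. Then $T_0=I$, $T_m=I+T$ and
\[
T_kT_{k-1}^{-1}=I+c_kB_k^*B_kT\,T_{k-1}^{-1}.
\]
So $I+T$ is a product of $m$ maps of the previous kind, and (\ref{move}) follows.

Let $E_i$ and $P_i$ refer to the model. By (N), the linear map $B_i^*u+v\mapsto B_i^{0*}u+P_i^\perp v$ is within $C\eps$ of the identity. It sends $\mu_i$ to a product $\ell_i(\cdot-b_i)\otimes\nu_i$ on $E_i\oplus E_i^\perp$. By (\ref{move}), $\mu$ is within $C\eps$ of this product, for each $i$. Proposition~\ref{bern} provides a standard density $g$ with $\|\mu-g\|_1\le C\eps$. Taking marginals on $E_i$,
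\[
\|f_i-g_i(\cdot+b_i)\|_1\le C\eps .
\]
Undoing the normalization gives the main assertion.

In case (a) we could take $B=B^0$ in (N), and then $(g_i(\cdot+b_i))$ is a minimizer.

In case (b), $g$ is Gaussian. Let $\Sigma$ and $\Sigma_i$ be the covariances of $g$ and $g_i$. Then $\Sigma_iB_i^0=B_i^0\Sigma$ and $\Sigma=\sum c_iB_i^{0*}\Sigma_iB_i^0$. Since $g_i$ is close to a member of $\mathcal L_C$, these matrices lie between $cI$ and $CI$. We have
\[
\Phi((\Sigma_i))-\Phi(I)=\log\det\sum c_iB_i^*\Sigma_iB_i-\log\det\sum c_iB_i^*B_i-\sum c_i\log\det\Sigma_i .
\]
The right side is a smooth function of $(B_i)$ which vanishes at $B^0$. Its derivative at $B^0$ in the direction $(\xi_i)$ is
\[
2\sum c_i\tr(\Sigma^{-1}\xi_i^*\Sigma_iB_i^0)-2\sum c_i\tr(\xi_i^*B_i^0)=0 .
\]
By (N), $\Phi((\Sigma_i))\le4\delta+C\eps^2$. Thus $\df(\tilde f)\le C\delta$. \qed

\section{Optimality and applications}

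\subsection{Optimality of the theorem}

The first part of the next proposition shows that every standard tuple is needed in Theorem~\ref{main}. The second shows that $\sqrt\delta$ cannot be improved, for any datum.

\begin{prop}\label{opt}
(i) Let $g_i$ be upper semicontinuous densities on the spaces $E_i$ of the model, with exponential decay. For every $\eta>0$ there are linear isomorphisms $\Lambda_i$ such that the deficit of $(\Lambda_{i\#}g_i)$ for $B$ is at most $\eta$ plus the deficit of $g$ for $B^0$.

(ii) Let all $c_i<1$. For all small $s>0$ there is $f$ with $\df(f)\le s^2$ such that $\sum\|f_i-\Lambda_{i\#}g_i\|_1\ge cs$ for every standard tuple $g$ and all affine isomorphisms $\Lambda_i$.
\end{prop}

\pf (i) Up to equivalence, the $B_i^*$ are block upper triangular with the same diagonal blocks as $B_i^{0*}$. Multiplying the $(k,l)$ blocks by $t^{l-k}$ gives equivalent data $B^t$, which tend to $B^0$ as $t\to0$. They all have $D=1$, by multiplicativity. The corresponding sup-convolutions satisfy $\Sc^tg(y)\le C'e^{-|y|/C'}$ uniformly in $t\le1$. By semicontinuity and decay, $\limsup_{t\to0}\Sc^tg\le\Sc^0g$ pointwise. Fatou's lemma concludes.

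(ii) For the model, take $f_j=\gamma_I$ for $j\ge2$ and $f_1=\gamma_Ie^{sa}/Z$. Here $a(x)=\sin\langle x,e\rangle$ for a unit vector $e\in E_1$, and $Z$ is the normalizing constant. If $y=\sum c_jx_j$, then
\[
\prod\gamma_I(x_j)^{c_j}\le\gamma_I(y)e^{-c_1|x_1-P_1y|^2/2},\qquad
sa(x_1)-\tfrac12|x_1-P_1y|^2\le sa(P_1y)+\tfrac{s^2}2 .
\]
By Jensen's inequality, $\int\gamma_I(y)e^{c_1sa(P_1y)}dy\le Z^{c_1}$. So the deficit is at most $c_1s^2/2$. By (i), linear images of the $f_i$ have deficit at most $s^2$ for $B$.

Suppose now that $\sum\|f_i-\Lambda_{i\#}g_i\|_1\le\eta$. Every $\sigma$ containing $1$ also contains some $j\ge2$, because $c_1<1$. Then $h_\sigma$ is a marginal of $g_j$, so it is within $\eta$ of a Gaussian density. Hence $f_1$ is within $(n+1)\eta$ of a Gaussian density. But $f_1=\gamma_I+sa\gamma_I+O(s^2)$ in $L_1$. As $a$ is not a polynomial, $a\gamma_I$ is not tangent to the manifold of Gaussian densities. So $\eta\ge cs$. \qed

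We deduce that the criterion found by Ammari and Figalli \cite{AF} for the direct inequality also governs the reverse one.

\begin{coro}
For a datum with $D>0$, the following are equivalent.
\begin{itemize}
\item There are no critical subspaces $V\subset V'$ with $\dim V'=\dim V+1$.
\item Whenever $\df(f^{(k)})\to0$, the $L_1$ distance from each $f_i^{(k)}$ to the Gaussian densities tends to $0$.
\item For every $\delta>0$, every tuple of deficit at most $\delta$ is within $C\sqrt\delta$ of a Gaussian tuple of deficit at most $C\delta$.
\end{itemize}
\end{coro}

\pf The first condition forces $c_i<1$, since the lines of $\im B_i^*$ are critical when $c_i=1$. So it implies the third by Theorem~\ref{main}(b). The third implies the second. If the first fails, complete $V\subset V'$ to a maximal chain. The resulting model has a space $H_\sigma$. Proposition~\ref{opt}(i), applied to a standard tuple in which $h_\sigma$ is uniform on a ball, contradicts the second condition. \qed

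\subsection{Sums of sets in subspaces}

For a geometric datum and compact sets $K_i\subset E_i$, (RBL) gives the Brunn-Minkowski type inequality $\vol(\sum c_iK_i)\ge\prod\vol_{E_i}(K_i)^{c_i}$ of \cite{Ba}. Here is its stable form.

\begin{coro}
Consider a geometric datum with all $c_i<1$. Let $K_i\subset E_i$ be compact sets of positive measure, and let $\delta>0$ satisfy
\[
\vol\Big(\sum c_iK_i\Big)\le e^\delta\prod\vol_{E_i}(K_i)^{c_i}.
\]
If $H_0\neq\{0\}$, then $\delta\ge c$. If $H_0=\{0\}$, there are convex bodies $L_\sigma\subset H_\sigma$ and points $b_i\in E_i$ such that, for all $i$,
\[
\vol_{E_i}\Big(K_i\,\triangle\,\Big(b_i+\sum_{\sigma\ni i}L_\sigma\Big)\Big)\le C\sqrt\delta\,\vol_{E_i}(K_i).
\]
\end{coro}

\pf We may assume that $\delta$ is small, since otherwise very small bodies $L_\sigma$ will do. Let $f_i=a_i1_{K_i}$ be the uniform density on $K_i$. By Theorem~\ref{main}(a) and the description of minimizers in \cite{BKX}, after translations $\|f_i-g_i\|_1\le C\sqrt\delta$ for a standard tuple $g$. It follows that
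\[
\int g_i\min\big(1,|\log(g_i/a_i)|\big)\le C\sqrt\delta .
\]
By Fubini's theorem, each factor $h$ of the product $g_i$ satisfies $\int h\min(1,|\log(h/a)|)\le C\sqrt\delta$ for some $a>0$.

For a Gaussian factor of positive dimension this integral is bounded below, which gives the first assertion. For $h=h_\sigma$, let $L_\sigma$ be the convex set $\{h\ge a/2\}$. The same bound gives $\|h-a1_{L_\sigma}\|_1\le C\sqrt\delta$. So $f_i$ is within $C\sqrt\delta$ of the uniform density on $\sum_{\sigma\ni i}L_\sigma$, and the second assertion follows. \qed

\end{document}
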